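# Convex obstacles in the plane: marked length spectrum and the shape of analytic tables

Claude

*Autonomous unpublished manuscript*

**Abstract:** *Remove from the plane $m\ge3$ convex obstacles with analytic boundary, no three of which meet a common line. Each periodic billiard orbit is labelled by the obstacles it hits, and the lengths of these orbits form the marked length spectrum. That this spectrum determines a generic table was known only when a pair of obstacles has two axes of symmetry. We solve the generic inverse problem without symmetry: the tables which are not determined by their marked length spectrum, among all analytic tables, lie in a countable union of finite dimensional sets.*

Fix $m\ge 3$. A *table* is a collection $O=(O_1,\dots,O_m)$ of disjoint compact convex sets in the plane, with real analytic boundaries of positive curvature, such that no line meets three of them. Put $\nu(\theta)=(\cos\theta,\sin\theta)$. We identify $O$ with its support functions
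$$h=(h_1,\dots,h_m),\qquad h_a(\theta)=\max_{q\in O_a}\langle q,\nu(\theta)\rangle ,$$
and measure the distance between tables in the supremum norm. The point of $\partial O_a$ with normal $\nu(\theta)$ is $\gamma(\theta)=h_a\nu+h_a'\nu'$.

A cyclic word in $1,\dots,m$ without equal neighbours is the itinerary of exactly one periodic billiard orbit. The *marked length spectrum* assigns to the word the length of that orbit. Two tables are *isospectral* if these functions agree. They are *congruent* if one isometry takes each $O_a$ to $\tilde O_a$. We call a table *determined* if every table isospectral to it is congruent to it. We shall prove that all tables are determined, apart from countably many finite dimensional sets.

Whether isospectral tables are congruent was asked by Bálint, De Simoi, Kaloshin and Leguil [BDKL]. Periodic orbits miss whole arcs of the boundary, so it is natural to pose the question for analytic tables. The best answer so far is the following.

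**Theorem:** [De Simoi, Kaloshin, Leguil] *Consider the tables, analytic in a fixed strip, in which $O_1$ and $O_2$ are mirror images of each other and each is symmetric about their common perpendicular. This class has an open and dense subset in which isospectral tables are congruent.*

Their proof [DKL] recovers the Birkhoff normal form of the orbit between $O_1$ and $O_2$. This is a single power series, and the symmetries are what allow it to determine two curves. Without symmetry, the spectrum is known to determine the dynamics. Isospectral tables are conjugate on their trapped sets, smoothly in the sense of Whitney [FL], and analytically near a homoclinic orbit [Osterman]. Osterman deduced that the spectrum and two of the obstacles determine the third. What has been missing is a way to pass from the conjugacy to the geometry when no obstacle is given.

One step of our proof has a parallel in the work of Przytycki and Tangerman on scaling functions [PT]. They magnify a deep piece of a hyperbolic Cantor set, where the dynamics is nearly affine. Since the set has several points at every scale, the derivatives of one map can be computed in several ways, and the answers have to agree. Like them we magnify and use nearby points, here to estimate the first variation of an isospectral pair, in the complex domain. The Taylor expansions at two neighbouring points of the magnified Cantor set describe the same function. The maximum principle then bounds this function on a larger neighbourhood by its size on a smaller one, and such an estimate leaves room for only finitely many parameters.

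We need some notation. A nontangential collision with $O_a$ has coordinates $(s,r)$, where $s$ is arclength and $r\in(-1,1)$ is the tangential component of the velocity. These collisions form an annulus $\mathcal M_a$. Put $c=\sqrt{1-r^2}$. We also use the coordinates $(\theta,p)$ with $p=r\,ds/d\theta$, in which the form
$$\lambda=r\,ds=p\,d\theta$$
does not depend on the table. Let $F$ be the billiard map, $\ell$ the length of the next free flight, $\kappa$ the curvature, and $I(s,r)=(s,-r)$. The following facts are standard [CM], [Morita].

**(F1)** $F$ is analytic where defined, $IFI=F^{-1}$, and $F^*\lambda-\lambda=d\ell$.

**(F2)** In the coordinates $(s,r)$ all four entries of $DF$ are negative. In particular $d\theta$ and $d(\theta\circ F^j)$ are never proportional if $j\neq0$. With subscripts for successive collisions,
$$\frac{\partial s_2}{\partial r_0}=\frac{\ell_0+\ell_1+2\kappa_1\ell_0\ell_1/c_1}{c_0c_2}.\tag{1}$$

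**(F3)** The orbits defined for all time form a compact hyperbolic set $\Lambda$, coded bijectively by the itineraries $(a_j)_{j\in\mathbb Z}$ with $a_j\ne a_{j+1}$. The collisions with a given past $(a_j)_{j\le0}$ form an arc of an unstable manifold. Those with a given future form an arc of a stable manifold. The slope $dr/ds$ is positive on $E^u$ and negative on $E^s$. Hence for $e^u\in E^u$ and $e^s\in E^s$,
$$d\lambda(e^u,e^s)>0\iff d\theta(e^u)\,d\theta(e^s)>0.\tag{2}$$

Objects belonging to a second table carry a tilde, and $\tilde x\in\tilde\Lambda$ has the same itinerary as $x\in\Lambda$. Let $H\subset\Lambda$ consist of the points whose itinerary alternates between $1$ and $2$ in the far past and in the far future.

We begin with the conjugacy. For one homoclinic orbit it is Osterman's theorem. We need all of $H$, and also the function $S$ below, so we give a proof. Like his, it uses periodic orbits which approach the orbit $12$ twice.

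**Theorem 1:** *Let $O$ and $\tilde O$ be isospectral. At the points $x\in H$ there are germs of an analytic map $\Psi$ and an analytic function $S$, with $\Psi(x)=\tilde x$ and $\Psi I=I\Psi$, such that*
$$\Psi F=\tilde F\Psi,\qquad \Psi^*\lambda-\lambda=dS,\qquad \tilde\ell\circ\Psi-\ell=S\circ F-S.\tag{3}$$
*They have the following continuation property. Suppose that $x,y\in H$ have the same symbols on a finite interval of times $\mathcal T\ni0$. Then the germs at $y$ of $S$, $F^j$ and $\tilde F^j\Psi$, $j\in\mathcal T$, are analytic continuations of their germs at $x$, along one common path.*

**Proof:** Let $x_{12}\in\mathcal M_1$ be the point of period two between $O_1$ and $O_2$. By the theorem of [Moser], in its reversible form [DKL], [Osterman], there is an analytic chart $(\xi,\eta)$ on a small square around $x_{12}$ in which
$$d\lambda=d\xi\wedge d\eta,\qquad I(\xi,\eta)=(\eta,\xi),\qquad F^2(\xi,\eta)=(\xi e^{B'(J)},\eta e^{-B'(J)}),\qquad J=\xi\eta .$$
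Here $\mu=e^{B'(0)}>1$, and the sign of $d\lambda$ is forced by (2). We let $B(0)$ be the length of the orbit $12$.

Write $\lambda=-\eta\,d\xi+dZ$ in the chart. For an orbit segment from $(\xi,\eta)$ to $(\xi',\eta')$, let $\hat\ell$ be its length plus $Z(\xi,\eta)-Z(\xi',\eta')$. By (F1), $d\hat\ell=\eta\,d\xi-\eta'd\xi'$. For one application of $F^2$ this gives $\hat\ell=B-JB'$.

An *excursion* $w$ is a segment of a nonperiodic orbit in $H$ from a point $(\xi_w,0)$ to a point $(0,\eta_w)$. We take it long enough that the corresponding segment for $\tilde O$ is also of this form. Stable and unstable manifolds are transverse. So the nearby orbit segments are parametrized by $J=\xi\eta$ and $J'=\xi'\eta'$. Define the analytic germ
$$M_w(J,J')=\hat\ell+J'-J\log|\xi|-J'\log|\eta'| .$$
Then
$$dM_w=-\log|\xi|\,dJ-\log|\eta'|\,dJ'.$$
Thus $M_w$ and the signs of $\xi_w,\eta_w$ determine both $\hat\ell$ and the transition map along $w$. Fix an excursion $w_0$ which is its own time reversal, taken from $\dots2121\,3\,1212\dots$. Then $\xi_{w_0}=\eta_{w_0}$, and $M_{w_0}$ is symmetric.

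Fix excursions $w,w'$ and integers $j_1,j_2$. Put $n_i=n+j_i$, with $n$ large. Consider the periodic orbit which follows $w$, makes $n_1$ steps of $F^2$ at a level $J_1$, follows $w'$, and makes $n_2$ steps at a level $J_2$. The equations for this orbit say that $(J_1,J_2)$ is a critical point of
$$\mathcal A=M_w(J_2,J_1)+M_{w'}(J_1,J_2)+\sum_{i=1,2}\big(n_iB(J_i)+J_i\log|J_i|-J_i\big),$$
where $J_1,J_2$ have the signs of
$$y_1=\eta_w\xi_{w'}\mu^{-j_1},\qquad y_2=\eta_{w'}\xi_w\mu^{-j_2}.$$
After exponentiation these equations are solved by the contraction principle:
$$J_i=y_i\mu^{-n}\big(1+O(n\mu^{-n})\big).\tag{4}$$
Adding the values of $\hat\ell$ shows that the length of the orbit is the critical value of $\mathcal A$. By (4) it equals
$$(n_1+n_2)B(0)+M_w(0)+M_{w'}(0)-(y_1+y_2)\mu^{-n}+O(n\mu^{-2n}).$$
Therefore $B(0)$, $\mu$, all $M_w(0)$ and all products $\eta_w\xi_{w'}$ are the same for both tables. Change the sign of the second chart if necessary, so that $\tilde\xi_{w_0}=\xi_{w_0}$. Then $\tilde\xi_w=\xi_w$ and $\tilde\eta_w=\eta_w$ for all $w$. So $\tilde B-B$ and all $\tilde M_w-M_w$ have no terms of degree less than $2$.

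Suppose they have no terms of degree less than $k$, where $k\ge2$. Call their parts of degree $k$ respectively $B_kJ^k$ and $P_w$. The function $(1-t)\mathcal A+t\tilde{\mathcal A}$, $0\le t\le1$, has a critical point which depends smoothly on $t$ and satisfies (4). The derivative in $t$ of the critical value is the value of $\tilde{\mathcal A}-\mathcal A$ at that point. Integrating in $t$ and using isospectrality, we get
$$B_k(n_1y_1^k+n_2y_2^k)+P_w(y_2,y_1)+P_{w'}(y_1,y_2)=O(n^2\mu^{-n}).$$
The choice $w=w'$, $j_1=j_2$ gives $B_k=0$. The remaining polynomial vanishes for all $j_1,j_2$, hence identically. Since $P_{w_0}$ is symmetric, $w=w'=w_0$ gives $P_{w_0}=0$. Then $w'=w_0$ gives $P_w=0$. By induction, $\tilde B=B$ and $\tilde M_w=M_w$.

Let $\Psi$ identify the two charts, and put $S=\tilde Z\circ\Psi-Z$. The first and last equations in (3) transport these germs along orbits, and the transport preserves the middle equation by (F1). Because $\tilde B=B$, it is consistent within the chart. Because $\tilde M_w=M_w$, transport to $x\in H$ from the past and from the future gives the same result. The identity $\Psi I=I\Psi$ holds in the chart and is transported as well.

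For the last assertion, let $z\in H$ have the past of $x$ and the future of $y$. By (F3), an unstable arc joins $x$ to $z$, and the maps $F^j$, $j\in\mathcal T$, are defined along it. The same holds for $\tilde x$ and $\tilde z$. A high backward iterate takes both arcs into the $\xi$-axes. There their endpoints correspond under $\Psi$, so the arcs do too. Transporting forward continues the germs from $x$ to $z$. In the same way a stable arc continues them from $z$ to $y$. ∎

The conjugacy puts two position functions, $\theta$ and $\theta\circ\Psi$, on one phase space. We show next that they are independent unless the tables are congruent.

**Theorem 2:** *Let $O$ and $\tilde O$ be isospectral. Suppose that for some $j\in\mathbb Z$ the form*
$$\Theta_j=d\theta\wedge d(\theta\circ\Psi\circ F^j)$$
*vanishes identically near a point of $H$. Then the tables are congruent.*

**Proof:** We may change the symbols outside the interval of times between $0$ and $j$, by the continuation property. So we can assume that the point, $y\in\mathcal M_a$, satisfies $Iy=y$. At $y$ the derivative $D\Psi$ commutes with $DI$ and so preserves its eigenspace $\ker d\theta$. Thus $d\theta$ and $d(\theta\circ\tilde F^j)$ are proportional at $\tilde y$, and $j=0$ by (F2).

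Near $y$ the map $\Psi$ now preserves vertical lines and area, and commutes with $I$. Hence it has the form
$$\Psi(s,r)=\big(\phi(s),\,r/\phi'(s)\big),\tag{5}$$
and $S$ is constant. By continuation, $S$ equals this same constant near every point of $H\cap\mathcal M_a$. Near each such point $\Psi^*\lambda=\lambda$, so (5) holds there with some germ $\phi$.

Fix $b\ne a$. Choose $x\in H\cap\mathcal M_a$ whose itinerary is symmetric about time $1$ and alternates between $a$ and $b$ for a long time. Then $F^2x=Ix$. Also $x$ is close to the orbit of period two, so for $s$ near $s(x)$ the tangent line at $s$ misses $O_b$ and separates it from the interior of $O_a$. The same is true for $\tilde O$. Put
$$L=\ell+\ell\circ F,\qquad (s_2,r_2)=F^2(s,r),\qquad(\tilde s_2,\tilde r_2)=\tilde F^2\big(\phi(s),r/\phi'(s)\big).$$
By (3) and $\Psi I=I\Psi$, we have near $x$
$$L(s,r)=\tilde L\big(\phi(s),r/\phi'(s)\big),\qquad \tilde s_2=\phi(s_2).\tag{6}$$

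We claim that $|\phi'|=1$. Fix $s$ near $s(x)$. Let $R_s$ be the largest open interval of values $r$ around $r(x)$ for which the trajectory hits $O_b$ and returns to $O_a$, both times transversally. At an end of $R_s$ some collision becomes tangential. It is not the initial one, by the choice of $x$. It is not the one with $O_b$, because an undeflected ray cannot return to $O_a$. So $|r_2|\to1$. By (1), the derivative
$$\partial_rL=r_2\,\partial_rs_2$$
is unbounded at both ends of $R_s$. The same holds for $\tilde O$. The two sides of the first identity in (6) are therefore analytic in $r$ on the same maximal interval $R_s$, and they agree on it.

The map $r\mapsto s_2$ is a diffeomorphism from $R_s$ onto an interval $E_s\subset\mathbb R$ containing $s(x)$. The formula $\phi(s_2)=\tilde s_2$ continues $\phi$ analytically to $E_s$. Differentiating the first identity in (6) gives $r_2=\tilde r_2\,\phi'(s_2)$. Hence $|\phi'|$ tends to $1$ at the endpoint $e(s)=\sup E_s$.

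Retracing the trajectory tangent at $e(s)$ recovers $s$, up to the choice of a direction. So $e$ takes uncountably many values. All but at most one of them lie in the open interval $\bigcup_sE_s$, on which $\phi$ is analytic. This proves the claim.

After reflecting $\tilde O$ if necessary and moving the origin of arclength, $\phi(s)=s$. Then $F^2=\tilde F^2$ and $L=\tilde L$ near $x$. For each $s$, the equation $s_2=s$ singles out the perpendicular to $O_b$. Let $\Delta(s)$ be its length. On these perpendiculars,
$$L=2\Delta,\qquad \partial_rs_2=\frac{2\Delta(1+\kappa_b\Delta)}{c^2},\qquad \Delta''=\kappa_ac+\frac{\kappa_bc^2}{1+\kappa_b\Delta},$$
where $\kappa_a,\kappa_b$ are the curvatures at the two ends. These equations determine $\Delta$, $\kappa_b$ and $\kappa_a$ in turn.

So an isometry $\iota_b$ takes an arc of $\partial O_a$ to an arc of $\partial\tilde O_a$ and induces $\Psi$ near $x$. It also matches the feet of the perpendiculars, which fill arcs of $\partial O_b$ and $\partial\tilde O_b$. By analyticity, $\iota_bO_a=\tilde O_a$ and $\iota_bO_b=\tilde O_b$. By continuation, $\iota_b$ induces $\Psi$ near every point of $H\cap\mathcal M_a$. Hence it does not depend on $b$. ∎

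The form $\Theta_0$ always has zeros, for instance at the fixed points of $I$. We avoid the zeros by passing to a thinner Cantor set.

**Lemma 1:** *Let $O$ and $\tilde O$ be isospectral and not congruent. There is a compact invariant set $K\subset\Lambda$, meeting every $\mathcal M_a$, with these properties.*

**1.** *The equations (3) have an analytic solution $\Psi,S$ in a neighbourhood of $K$, and $\Psi$ preserves itineraries.*

**2.** *There is a constant $C$ such that, for all $x\in K$ and all small $t>0$, the unstable arc of $x$ contains a point $y\in K$ with $t/C\le|x-y|\le t$.*

**3.** *At each point of $K$, no two of the covectors $d(\theta\circ F^i)$, $d(\theta\circ\Psi\circ F^j)$, $i,j\in\mathbb Z$, are proportional.*

**Proof:** Let $W$ be the word $3\dots m$, and let $\Gamma\subset H$ be the closure of the orbit $\dots1212\,W\,1212\dots$. At all but finitely many points of $\Gamma$, the germs in Theorem 1 come directly from the chart or its image under $F$. So they fit together to solve (3) near a compact neighbourhood $V$ of $\Gamma$.

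Along orbits which stay in $V$, the map $D\Psi$ preserves stable and unstable directions. Hence $\ker d(\theta\circ\Psi\circ F^j)$ tends uniformly to $E^s$ as $j\to\infty$, and to $E^u$ as $j\to-\infty$. So there is $j_0$ such that $\Theta_j$ has no zero on these orbits for $|j|>j_0$. By Theorem 2, on a smaller neighbourhood $V'$ of $\Gamma$ the forms $\Theta_j$ with $|j|\le j_0$ have nowhere dense zero sets.

The words $(12)^nW(12)^{n+1}$ and $(12)^{n+1}W(12)^n$ have the same length $T$. Concatenating them according to $\omega\in\{0,1\}^{\mathbb Z}$ gives a point $x(\omega)\in\Lambda$. Fix $n$ so large that the orbits of all these points stay in $V'$. Let $\Sigma$ be the set of $x$ with $\Theta_j(F^ix)=0$ for some $|j|\le j_0$ and $0\le i<T$. Near the compact set of all $x(\omega)$, this is a nowhere dense analytic subset of a surface. So it is covered there by finitely many $C^1$ arcs. Cut these into short arcs. On each of them either all chords make a definite angle with $E^u$, or all chords make a definite angle with $E^s$.

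Call a binary word of length $2N+1$ *bad* if it is $\omega_{-N}\dots\omega_N$ for some $\omega$ with $x(\omega)\in\Sigma$. We claim that the proportion of bad words is exponentially small in $N$.

Take $x=x(\omega)$ and $y=x(\omega')$ on an arc transverse to $E^u$. Suppose that $\omega$ and $\omega'$ agree on $[-N,0]$ and differ somewhere in $(0,\epsilon N]$. Let $z$ have the past of $x$ and the future of $y$. Then
$$|z-y|\le Ce^{-N/C},\qquad |z-x|\ge C^{-1}e^{-C\epsilon N}.$$
For a small fixed $\epsilon$ and large $N$, the chord $xy$ is thus nearly parallel to the short unstable chord $xz$. This is impossible. So on this arc the symbols in $[-N,0]$ determine those in $(0,\epsilon N]$. Arcs transverse to $E^s$ are treated by reversing time. The proportion of bad words is therefore at most $C2^{-\epsilon N}$.

Choose two binary words $\mathbf u,\mathbf v$ of length $2N+1$ independently and uniformly at random. Each subword of that length in $\mathbf{uu},\mathbf{uv},\mathbf{vu},\mathbf{vv}$ is uniformly distributed. For large $N$ we can therefore pick $\mathbf u\ne\mathbf v$ so that none of these $O(N)$ subwords is bad. Let $K$ consist of the orbits of the points $x(\omega)$, where $\omega$ runs over all concatenations of $\mathbf u$ and $\mathbf v$.

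Property 1 is clear. No $\Theta_j$ vanishes on $K$, and with (F2) this gives property 3. For property 2, exchange $\mathbf u$ and $\mathbf v$ in the $k$-th future block of $x$. By bounded distortion, the distance from $x$ to the new point is comparable to $\|DF^{k(2N+1)T}|E^u(x)\|^{-1}$. These numbers tend to zero, and consecutive ones have bounded ratio. ∎

We come to the estimate on the magnified Cantor set. Fix a pair of tables and a set $K$ as in Lemma 1, and mark the objects of this pair with a star. Put
$$\theta^1_*=\theta,\qquad\theta^2_*=\theta\circ\Psi_*,\qquad c^1_*=c_*,\qquad c^2_*=\tilde c_*\circ\Psi_* .$$
Let $K_t$ be the union of the complex balls of radius $t$ about the points of $K$, in the coordinates $(\theta,p)$. Write $\|\cdot\|_t$ for the supremum on $K_t$. Fix a small $\rho_0$ such that the starred objects are holomorphic near $K_{\rho_0}$.

**Lemma 2:** *For every $A>1$ there is $C_A$ such that the following holds for all small $\rho$. Let $F,\theta^\alpha,c^\alpha$ $(\alpha=1,2)$ be holomorphic on $K_{\rho_0}$ and differ there by at most $\rho^2$ from $F_*,\theta^\alpha_*,c^\alpha_*$. Let $u$ and*
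$$f^\alpha=c^\alpha\cdot n^\alpha(\theta^\alpha)$$
*be holomorphic on $K_{\rho_0}$, where $n^\alpha$ is a function of one variable for each obstacle. Put*
$$g=u\circ F-u-f^1-f^2,\qquad Q(t)=\max\big(\|u\|_t,\|f^1\|_t,\|f^2\|_t\big).$$
*Then*
$$Q(A\rho)\le C_A\big(Q(\rho/A)+\|g\|_{C_A\rho}\big).$$

**Proof:** We will choose small constants $\epsilon,\sigma,\delta$, in this order, depending only on the starred data. All radii $t$ below lie within a bounded factor of $\rho$, the factor depending on $A$. We use only boundedly many iterates of $F$. At distance $O(t)$ from $x\in K$, the maps $F^j$ and $\theta^\alpha\circ F^j$ then differ by $O(t^2)$ from the affine parts at $x$ of the starred maps. For small $\rho$ such errors are absorbed by changing a radius by a factor $e^{-\delta}$.

At $x\in K$ choose $e^u\in E^u$ and $e^s\in E^s$ with $|e^u|=1$ and $d\lambda(e^u,e^s)=1$. Define the complex bidiscs
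$$P_x(\tau,t)=\{x+\xi e^u+\eta e^s:\ |\xi|\le te^{-\tau},\ |\eta|\le te^{\tau}\}.$$
Put $\chi_j(x)=\log|DF_*^je^u|$. The affine part of $F_*^j$ maps $P_x(\tau,t)$ onto $P_{F_*^jx}(\tau-\chi_j(x),t)$.

Write $v\xi+v'\eta$ for the linear part of $\theta^\alpha_*\circ F_*^j$ at $x$. The maps $F_*$ and $\Psi_*$ preserve $d\lambda$ and the hyperbolic splitting, so $vv'>0$ by (2). Call
$$\tau^\alpha_j(x)=\tfrac12\log(v/v')$$
a *node* at $x$. The linear part maps $P_x(\tau_j^\alpha+\sigma,t)$ onto a disc of radius
$$2t\sqrt{vv'}\,\cosh\sigma.\tag{7}$$

We have $\tau_j^\alpha(x)=\tau^\alpha_0(F_*^jx)+\chi_j(x)$. So the nodes are continuous in $x$, and they tend to $\pm\infty$ with $j$, uniformly and with bounded steps. They are distinct by Lemma 1. A *gap* is the closed interval between two consecutive nodes. By compactness, the lengths of all gaps lie between two positive constants $\beta_0$ and $\beta_1$.

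To a gap $G$ at $x$ we attach the function
$$U_{x,G}=u+\sum_{j\ge0,\ \tau_j^\alpha\le\min G}f^\alpha\circ F^j-\sum_{j<0,\ \tau_j^\alpha\ge\max G}f^\alpha\circ F^j ,$$
where the sums run over $\alpha$ and $j$. The functions of two adjacent gaps differ by the single term $f^\alpha\circ F^j$ belonging to their common node. The definition of $g$ gives
$$U_{F_*x,\,G-\chi_1(x)}\circ F=U_{x,G}+g.\tag{8}$$

Let $\tau_0$ be a bound for $|\chi_1|$ and $|\tau^\alpha_0|$ on $K$. Call a gap *central* if it meets $[-\tau_0,\tau_0]$. Let $N(t)$ be the supremum of $|U_{x,G}|$ on $P_x(\tau,t)$, over all $x\in K$, all central gaps $G$ and all $\tau\in G$. Then
$$N(t)\le C\,Q(Ct),\qquad Q(t/C)\le C\,N(t).\tag{9}$$
The first inequality is immediate. For the second, $f^\alpha$ is the difference of the functions of two central gaps, and $u$ differs from such a function by boundedly many terms $f^\alpha\circ F^j$.

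By (9), the lemma follows by iterating, a bounded number of times, the inequality
$$N(e^{\epsilon'}t)\le5N_1,\qquad N_1=N(t)+C\|g\|_{Ct},\tag{10}$$
where $\epsilon'>0$ and $C$ depend only on the starred data. We now prove (10).

A gap which meets $[-\tau_0-\beta_1,\tau_0+\beta_1]$ is carried to a central gap by a bounded iterate of $F_*$. So (8) gives, for every such gap,
$$|U_{x,G}|\le N_1\quad\text{on }P_x(\tau,e^{-\delta}t),\qquad\tau\in G.\tag{11}$$
Fix $x$ and a central gap $G$, and write $U=U_{x,G}$.

*We first gain at one point of $G$, by using a second point of $K$.* Let $\tau$ be the midpoint of $G$. Magnify by setting $\xi=te^{-\tau}X$ and $\eta=te^{\tau}Y$. Fix $d_1>0$, small in terms of $\beta_0$. Lemma 1 provides a constant $d_0>0$ and a point $y\in K$ with coordinates $(d,o(1))$ as $t\to0$, where $d_0\le|d|\le d_1$. Changing the signs of $e^u$ and $e^s$, we may assume $d>0$.

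For small $t$ the interval $[\tau-\beta_0/4,\tau+\beta_0/4]$ lies in a gap at $y$ with the same indices $(\alpha,j)$ on each side as $G$. The function attached to that gap is therefore $U$ again. Apply (11) at $x$ and at $y$, to all bidiscs with parameter in this interval. With $\mathbb A$ the annulus $|\log|X||\le\beta_0/8$, we find that $|U|\le N_1$ on both sets
$$\{X\in\mathbb A,\ |Y|\le e^{-4\delta}/|X|\},\qquad\{X-d\in\mathbb A,\ |Y|\le e^{-4\delta}/|X-d|\}.$$

On the disc $\mathbb D=\{|X-1|\le d_0/4\}$, both $X$ and $X-d$ are interior to $\mathbb A$, and $|X-d|\le e^{-d_0/2}|X|$. Let $\varphi$ be the continuous function on $\mathbb A$ which is $0$ on $\partial\mathbb A$, equals $d_0/2$ on $\mathbb D$, and is harmonic in between. Consider
$$X\longmapsto\max\big\{|U(X,Y)|:\ |Y|\le e^{\varphi(X)-4\delta}/|X|\big\}.$$
This function is at most $N_1$ on $\partial\mathbb A\cup\mathbb D$. It is subharmonic in between, because the bound on $|Y|$ is locally the modulus of a holomorphic function of $X$. So it is at most $N_1$ on all of $\mathbb A$.

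Fix $\epsilon\in(0,\beta_0/4)$ such that $\varphi\ge4\epsilon$ on the unit circle, and require $\delta\le\epsilon/2$. Then $|U|\le N_1$ for $|X|=1$ and $|Y|\le e^{2\epsilon}$, and hence also for $|X|\le1$. In other words,
$$|U|\le N_1\quad\text{on }P_x(\tau+\epsilon,e^{\epsilon}t).\tag{12}$$

*Next we go slightly beyond the ends of $G$, with a loss of second order only.* Let $\tau^+=\tau_j^\alpha$ be the right end. Let $U^+$ belong to the next gap, so that $U^+-U=f^\alpha\circ F^j$. By (11),
$$|f^\alpha\circ F^j|\le2N_1\quad\text{on }P_x(\tau^+,e^{-\delta}t).$$
By (7) and Rouché's theorem, the image of this bidisc under $\theta^\alpha\circ F^j$ contains the disc of radius $2t\sqrt{vv'}e^{-2\delta}$ about $\theta^\alpha_*(F_*^jx)$. By (7) again, that disc contains the image of
$$P_x\big(\tau^++\sigma,\ e^{-3\delta}t/\cosh\sigma\big),\qquad0<\sigma\le\beta_0 .$$
Now $f^\alpha/c^\alpha$ is a function of $\theta^\alpha$ alone, and $c^\alpha\circ F^j$ is nearly constant and nonzero. So $|f^\alpha\circ F^j|\le4N_1$ on the last bidisc. By (11) for $U^+$, we have $|U|\le5N_1$ there. The left end $\tau^-$ is treated in the same way.

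*Finally we interpolate.* The logarithm of the maximum modulus on a bidisc is a convex function of the logarithms of its radii. So the set of $(\tau',\zeta)$ for which $|U|\le5N_1$ on $P_x(\tau',e^\zeta t)$ is convex. It contains the three points
$$(\tau+\epsilon,\ \epsilon),\qquad(\tau^\pm\pm\sigma,\ -3\delta-\sigma^2/2).$$
Hence it contains $(\tau',\epsilon')$ for every $\tau'\in G$, where
$$\epsilon'=\frac{\sigma\epsilon}{\beta_1+\sigma}-\frac{\sigma^2}2-3\delta .$$
This is positive if first $\sigma$ and then $\delta$ is chosen small. We have proved (10). ∎

Call a subset of a metric space *finite dimensional* if, for some $k$, it can be covered by $O(t^{-k})$ balls of radius $t$ as $t\to0$.

**Main Theorem:** *Let $m\ge3$. The set of pairs of tables which are isospectral and not congruent is a countable union of finite dimensional sets. Consequently, so is the set of tables which are not determined.*

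**Discussion of the statement:**

**1)** Nothing is assumed about the competing table beyond its being a table. It need not be generic or close to the given one, and its strip of analyticity may be arbitrarily narrow.

**2)** The exceptional set has finite dimensional pieces, which is much more than having positive codimension. The theorem can therefore be restricted to any infinite dimensional linear family. For instance, one may prescribe all obstacles but one.

**3)** The theorem also says something about every table, exceptional or not: the tables isospectral to it form a countable union of finite dimensional sets.

**Proof of Main Theorem:** To each pair in question, Lemma 1 attaches a set $K$ and a quadruple $z=(h,\tilde h,\Psi,S)$. Choose a strip of rational width in which $h$ and $\tilde h$ are holomorphic. Choose a complex neighbourhood of $K$ in which $\Psi$ and $S$ are holomorphic, and a smaller real neighbourhood on which (3) holds. Both can be taken to be finite unions of rational balls.

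There are countably many such choices of domains. For each choice, the quadruples which are holomorphic and satisfy (3) on these domains form a separable metrizable space under locally uniform convergence. By Lindelöf's theorem it is enough to prove a local statement:

*If $z_*$ comes with a set $K$ as above, it has a neighbourhood $\mathcal U$ in this space whose pairs $(h,\tilde h)$ form a finite dimensional set.*

Take $\rho_0$ and $\mathcal U$ so small that all maps below are holomorphic and uniformly bounded near $K_{\rho_0}$. The identities (3) persist there. Let $z_0,z_1\in\mathcal U$. From now on the subscripts $0,1$ refer to these two quadruples. Write $\Psi_i=(\vartheta_i,q_i)$ in the coordinates $(\theta,p)$, and put
$$n=h_1-h_0,\qquad\tilde n=\tilde h_1-\tilde h_0 .$$
Let $D(t)$ be the largest of the following four numbers: $\|\Psi_1-\Psi_0\|_t$, $\|S_1-S_0\|_t$, and the suprema of $|n|$ and $|\tilde n|$ on the complex $t$-neighbourhoods of $\theta(K)$ and $\vartheta_*(K)$ respectively.

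We shall fix a small $\rho$ and then shrink $\mathcal U$. The radii $t$ stay within a bounded factor of $\rho$. Constants $C$, and those implied by $O(\cdot)$, may depend on $\rho$ but not on $z_0,z_1$. The constants $C_1,C_2$ do not depend on $\rho$ either.

We first linearize (3). Let $\mathcal L_h(\theta,\theta')$ be the holomorphic extension of $|\gamma(\theta)-\gamma(\theta')|$, and define
$$\mathcal E_i(x,y)=\mathcal L_{\tilde h_i}\big(\vartheta_i(x),\vartheta_i(y)\big)-\mathcal L_{h_i}\big(\theta(x),\theta(y)\big)+S_i(x)-S_i(y).$$
At $y=F_ix$, the equations (3) give
$$\mathcal E_i=0,\qquad d_y\mathcal E_i=q_i\,d\vartheta_i-p\,d\theta-dS_i=0 .$$
The map $F_i$ is defined by $p=-\partial_1\mathcal L_{h_i}$ and $p'=\partial_2\mathcal L_{h_i}$. The implicit function theorem and Cauchy's estimates give $\|F_1-F_0\|_t\le CD(C_1t)$. It follows that on $K_t$
$$\mathcal E_1(x,F_0x)-\mathcal E_0(x,F_0x)=O\big(D(C_1t)^2\big).\tag{13}$$

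Let $r,c$ refer to the table $h_0$. The boundary point $\gamma$ changes by $n\nu+n'\nu'$. The velocity has normal component $c$ on departure and $-c$ on arrival. So along a flight of $F_0$, the first variation of $\mathcal L_h$ with respect to $h$ is
$$\psi\circ F_0-\psi-2c\,n(\theta),\qquad \psi=r\,n'(\theta)-c\,n(\theta).$$
Let $\tilde c,\tilde\psi$ be the corresponding functions for $\tilde h_0$ and $\tilde n$, composed with $\Psi_0$. Put
$$u_0=q_0(\vartheta_1-\vartheta_0)-(S_1-S_0),\qquad u=u_0+\tilde\psi-\psi .$$
Expanding (13) to first order gives
$$u\circ F_0-u=-2c\,n(\theta)+2\tilde c\,\tilde n(\vartheta_0)+g,\qquad\|g\|_t\le CD(C_1t)^2.\tag{14}$$
If $\mathcal U$ is small in terms of $\rho$, Lemma 2 applies to this equation, with $F=F_0$, $\theta^1=\theta$ and $\theta^2=\vartheta_0$.

The quantity $Q$ of that lemma is comparable to $D$:
$$Q(t)\le CD(C_1t),\qquad D(t)\le CQ(C_1t).\tag{15}$$
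The first inequality follows from Cauchy's estimates. For the second, $c$ and $\tilde c$ are bounded away from zero, and $\theta$ and $\vartheta_0$ are submersions. So $Q$ controls $n$ and $\tilde n$. On a smaller neighbourhood it then controls $\psi$, $\tilde\psi$, $u_0$ and $du_0$. The middle equation of (3) gives the exact identity
$$du_0=(\vartheta_1-\vartheta_0)\,dq_0-(q_1-q_0)\,d\vartheta_1 .$$
The covectors $dq_0,d\vartheta_1$ are close to the basis $dq_*,d\vartheta_*$. So $du_0$ controls $\Psi_1-\Psi_0$, and then $u_0$ controls $S_1-S_0$. This proves (15).

Take $A=4C_1$ and $C_2=C_1C_A$. Lemma 2, with (14) and (15), yields
$$D(4\rho)\le C\big(D(\rho)+D(C_2\rho)^2\big).$$
We absorb the quadratic term by interpolation, a device familiar in inverse problems [SU]. Fix $\rho$ so small that the preceding estimates hold and $(C_2\rho)^2\le4\rho\rho_0$. By Hadamard's three circles theorem, $\log D(t)$ is convex in $\log t$. Hence
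$$D(C_2\rho)^2\le D(4\rho)\,D(\rho_0).$$
Shrink $\mathcal U$ until $CD(\rho_0)\le\frac12$ for all $z_0,z_1\in\mathcal U$. Then
$$D(4\rho)\le2C\,D(\rho).\tag{16}$$

The passage from such an estimate to finite dimension is the classical argument of Poincaré and Siegel. Choose finite $\rho$-dense subsets of $K$, $\theta(K)$ and $\vartheta_*(K)$. Let $\mathcal J(z)\in\mathbb R^d$ list the Taylor coefficients up to order $k$ of $\Psi$, $S$, $h$ and $\tilde h$ at the respective points. Every point which enters $D(\rho)$ lies within $2\rho$ of a chosen point. So Cauchy's estimates give
$$D(\rho)\le C(k)\,|\mathcal J(z_1)-\mathcal J(z_0)|+2^{-k}D(4\rho).$$
For large $k$, this and (16) imply
$$D(4\rho)\le C'\,|\mathcal J(z_1)-\mathcal J(z_0)| .$$

The set $K$ meets every $\mathcal M_a$. Thus each component of $n$ and $\tilde n$ is bounded by $D(4\rho)$ on a fixed disc centred on the real axis. It is also uniformly bounded on a fixed strip. By the two constants theorem there is $\beta>0$ such that on the whole real circle
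$$|h_1-h_0|+|\tilde h_1-\tilde h_0|\le C''\,|\mathcal J(z_1)-\mathcal J(z_0)|^{\beta}.$$
The pairs coming from $\mathcal U$ are therefore a Hölder image of the bounded set $\mathcal J(\mathcal U)\subset\mathbb R^d$. They can be covered by $O(t^{-d/\beta})$ balls of radius $t$. This proves the local statement. The second assertion of the theorem follows by projecting to the first table. ∎

**Corollary:** *Let $h$ be any table. Let $\mathcal B$ be any infinite dimensional Banach space of $m$-tuples of real analytic functions on the circle, continuously included in $C^2$. In the open set of $v\in\mathcal B$ for which $h+v$ is a table, those for which $h+v$ is determined form a residual set.*

**Proof:** Taking closures in the supremum norm preserves finite dimensionality. So the tables which are not determined lie in a countable union of closed finite dimensional sets $Y_i$. Each set $\{v:h+v\in Y_i\}$ is closed in $\mathcal B$. It meets every affine subspace of sufficiently large finite dimension in a set of Lebesgue measure zero. Hence it has no interior. ∎

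One may take for $\mathcal B$ all $m$-tuples which are bounded and holomorphic in a given strip. This is generic determination without symmetry. One may also take a subspace which respects the symmetries of [DKL]. Then a generic symmetric table is determined among all analytic tables, symmetric or not.

**Remark:** We have not shown that the exceptional set is empty, so the question of [BDKL] remains open for an individual analytic table. Our generic set is residual, whereas the one in [DKL] is open and given by an explicit condition. The dimensions in the Main Theorem depend on the Cantor set of Lemma 1, and we have no uniform bound for them.

We close with random tables to which the symmetric theory does not apply.

**Example:** Start with three discs of different radii such that no line meets all three. Keep the second and third. Add to the support function of the first the series
$$\epsilon\sum_{k\ge2}\frac{X_k\cos k\theta+X_k'\sin k\theta}{k!},$$
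where the $X_k,X'_k$ are independent and uniformly distributed in $[-1,1]$. For small $\epsilon>0$ the result is always a table, and no two of its obstacles are congruent.

Fix one of the sets $Y_i$ from the proof of the Corollary. Condition on all coefficients except a finite number exceeding its dimension. The conditional probability that the table lies in $Y_i$ is zero. By Fubini's theorem and summation over $i$, the table is almost surely determined by its marked length spectrum among all analytic tables.
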